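\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ep}{\varepsilon}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[Critical zeros for cusp forms of real weight]{More than half of the zeros of the $L$-function of a cusp form of generic weight lie on the critical line}
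\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use a central limit theorem for long Dirichlet polynomials and the Kac--Rice formula to prove that, for almost every real weight, more than half of the zeros of the $L$-function of any holomorphic cusp form on $\SL_2(\Z)$ with real coefficients are simple and on the critical line, and more than a quarter are off the line. The same holds for any holomorphic newform multiplied by almost any positive power of an eta product.
\end{abstract}

\maketitle

\section{Introduction}

Selberg \cite{Selberg} showed that a positive proportion of the nontrivial zeros of $\zeta(s)$ have real part $\frac12$. The proportion was raised to $\frac13$ by Levinson \cite{Levinson}, to $\frac25$ by Conrey \cite{Conrey}, and recently to more than $\frac23$ by a pair correlation argument \cite{AF}.

Much less is known in degree two. For Hecke newforms, Hafner \cite{Hafner1,Hafner2} and Rezvyakova \cite{Rez} obtained a positive proportion, and Bernard \cite{Bernard} obtained $2.97\%$. Andersen and Thorner \cite{AT} reached $6.96\%$, and $8.96\%$ under the Ramanujan conjecture; see also \cite{CFKLT}. These arguments use a mollifier, so they need an Euler product, and the shifted convolution problem limits their strength.

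Cusp forms exist in every positive real weight. Their $L$-functions satisfy Hecke's functional equation, but as a rule they have no Euler product. The best lower bounds that we know in the literature for non-integral weight give $\gg T$ critical zeros up to height $T$, out of $\asymp T\log T$; see \cite{Lek,Ribeiro}, and \cite{Yoshida} for computations. Conrey and Ghosh \cite{CG} studied the $L$-functions of the real powers of the discriminant $\Delta$. They expected the Riemann hypothesis to fail for all but a discrete set of exponents, and proved that it fails for one. We show that for almost every weight a majority of the zeros nevertheless lie on the critical line.

Let $g\neq0$ be a holomorphic modular form of integral weight $\ell\ge0$ on $\Gamma_0(q)$, with any nebentypus. Call $g$ \emph{symmetric} if
\begin{equation}\label{eq:sym}
 \overline{g(i/(\sqrt q\,y))}=y^{\ell}g(iy/\sqrt q)\qquad(y>0).
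\end{equation}
The constant $1$ is symmetric, and so is a scalar multiple of any newform. For $r>0$ the function
\begin{equation}\label{eq:f}
 f(z)=g(z)\big(\eta(z)\eta(qz)\big)^r
\end{equation}
is a cusp form of weight $k=\ell+r$ with a unitary multiplier system, and it satisfies \eqref{eq:sym} with $k$ in place of $\ell$. Hence
\[
 \Lambda(s,f)=\int_0^\infty f(iy/\sqrt q)\,y^{s+\frac{k-1}2}\,\frac{dy}y
\]
is entire and $\Lambda(s,f)=\overline{\Lambda(1-\bar s,f)}$. Let $N(T)$ count its zeros $\rho$ with $0<\im\rho\le T$, with multiplicity. Let $N_0(T)$ count those with $\re\rho=\frac12$, and let $N_0^*(T)$ count those which are also simple.

\begin{theorem}\label{thm:main}
There is a set $\mathcal E\subset(0,\infty)$ of Lebesgue measure zero such that, for every $r\notin\mathcal E$ and every symmetric $g$ of any level and weight, the form \eqref{eq:f} satisfies
\[
 \liminf_{T\to\infty}\frac{N_0^*(T)}{N(T)}\ge\frac{\sqrt{13}}{5}e^{-1/3}=0.5166\ldots,\qquad
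 \limsup_{T\to\infty}\frac{N_0(T)}{N(T)}\le\frac{121\sqrt{13}}{585}=0.7457\ldots.
\]
\end{theorem}

A cusp form of weight $k$ on $\SL_2(\Z)$, with any multiplier system, equals $g\eta^{2r}$ for a modular form $g$ of level one and some $r\in(0,12]$ with $r\equiv k\pmod 2$. If its coefficients are real, then $g$ or $ig$ is symmetric. So for almost every $k$ the theorem covers all such forms, and in particular it covers almost every member of the Conrey--Ghosh family. We also locate the zeros which are off the line.

\begin{theorem}\label{thm:horizontal}
Let $f$ be as in Theorem \ref{thm:main} and let $y\ge1$. As $T\to\infty$, the lower and upper limits of
\[
 \frac1{N(T)}\#\Big\{\rho:\ 0<\im\rho\le T,\ \big|\re\rho-\tfrac12\big|>\frac y{\log T}\Big\}
\]
are both $\frac1{2y}+O(e^{-y/16})$, with an absolute implied constant.
\end{theorem}

These results have two limitations. They apply to no specified weight, and they do not improve the bound of \cite{AT} for the newforms themselves, which correspond to $r=0$. Also, we do not determine the proportion. We expect it to be $1/\sqrt3=0.5773\ldots$, as for random trigonometric polynomials \cite{Dunnage}.

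The proof uses no mollifier. The $L$-function is a series in $(n+\alpha)^{-s}$ with $\alpha$ proportional to $r$. As a function of $\alpha$, the term $(n+\alpha)^{-it}$ has frequency about $t/n$, so the dyadic pieces of the series behave like the terms of a lacunary series. This suggests a central limit theorem in the manner of Salem and Zygmund \cite{SZ}, which we prove by martingale approximation as in \cite{PS}. Heap and Sahay \cite{HS} conjectured similar Gaussian behavior for the Hurwitz zeta function.

In degree two the relevant Dirichlet polynomial has length $T$, and we cannot control its fourth moment. There are two steps that deal with this. First, we prove that the terms with $n\le T^{3/5}$ are Gaussian. Going past $T^{1/2}$, which would give only $46\%$, requires a count of near-solutions of $n_1n_2=n_3n_4$, $n_1+n_2=n_3+n_4$, together with the $L^4$ argument of Fefferman \cite{Fefferman} and C\'ordoba \cite{Cordoba}. Second, we prove that these terms are asymptotically \emph{independent} of the remaining ones. The Kac--Rice formula then needs only second moments of the remainder.

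\section{A local limit theorem}

Put $\alpha=r(q+1)/24$. For fixed $g$ we use $\alpha$ as the parameter, and write
\[
 f(z)=f_\alpha(z)=\sum_{n\ge0}a_\alpha(n)(n+\alpha)^{\frac{k-1}2}e((n+\alpha)z),\qquad e(z)=e^{2\pi iz}.
\]
Then $\Lambda(s,f)=\gamma(s)L(s,f)$, where
\[
 L(s,f)=\sum_{n\ge0}\frac{a_\alpha(n)}{(n+\alpha)^s},\qquad
 \gamma(s)=\Big(\frac{\sqrt q}{2\pi}\Big)^{s+\frac{k-1}2}\Gamma\Big(s+\frac{k-1}2\Big).
\]
The function $F(z)=y^k|f(z)|^2$ is $\Gamma_0(q)$-invariant. It is bounded and decays exponentially at the cusps, uniformly for $\alpha$ in a compact subset of $(0,\infty)$. Parseval's identity therefore gives Hecke's bound $\sum_{n\le x}|a_\alpha(n)|^2\ll x$, and $L(s,f)$ converges absolutely for $\re s>1$. The number
\[
 C_\alpha=\frac{(4\pi)^k}{\Gamma(k)\operatorname{vol}(\Gamma_0(q)\backslash\mathbb H)}
 \int_{\Gamma_0(q)\backslash\mathbb H}F(z)\,\frac{dx\,dy}{y^2}
\]
is positive and depends continuously on $\alpha$. Since the first nonzero term dominates $L(s,f)$ when $\re s$ is large, the usual application of the argument principle gives
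\begin{equation}\label{eq:RvM}
 N(T)=\frac T\pi\log T+O(T).
\end{equation}

Let $T$ be large, put $\cL=\log T$, and choose $t$ uniformly at random from $[T,2T]$. We write $\E$ for expectation and $\|X\|=(\E|X|^2)^{1/2}$. Averages over $\alpha$ will always be written separately. Let $\cH$ be the space of entire functions which are real on $\R$, with the topology of locally uniform convergence. We study the random element
\[
 Z_T(w)=\frac{\Lambda(\frac12+it+iw/\cL,f)}{\sqrt{2\cL}\,|\gamma(\frac12+it)|}
\]
of $\cH$. Its real zeros correspond to critical zeros of $\Lambda(s,f)$. We compare it with the Gaussian entire function
\begin{equation}\label{eq:G}
 G(w)=\int_{2/5}^1\cos(uw)\,dW_1(u)+\int_{2/5}^1\sin(uw)\,dW_2(u),
\end{equation}
where $W_1,W_2$ are independent standard Brownian motions. Put $T_m=\exp(\sqrt m)$.

\begin{theorem}\label{thm:limit}
For all $r$ outside a set of measure zero and all symmetric $g$, the following holds. Every subsequence of $(T_m)$ has a further subsequence along which $C_\alpha^{-1/2}Z_T$ converges in law to $Z=G+B$, where $B$ is a random element of $\cH$ independent of $G$, and
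\begin{equation}\label{eq:B}
 \E|B(w)|^2\le\int_0^{2/5}\cosh(2u\im w)\,du,\qquad \E B'(x)^2\le\int_0^{2/5}u^2\,du
\end{equation}
for $w\in\C$ and $x\in\R$. The law of $Z$ is invariant under real translations.
\end{theorem}

We deduce Theorems \ref{thm:main} and \ref{thm:horizontal} from this in Section \ref{sec:final}.

\section{From the $L$-function to Dirichlet polynomials}

Fix a compact interval $I\subset(0,\infty)$. We use throughout the mean value theorem of Montgomery and Vaughan \cite{MV}, in the form
\begin{equation}\label{eq:MV}
 \Big\|\sum_{n\ge0}c_n(n+\alpha)^{-it}\Big\|^2\ll\sum_{n\ge0}|c_n|^2\Big(1+\frac nT\Big).
\end{equation}
It holds uniformly for $\alpha$ in any compact subset of $(0,\infty)$. We need two facts about the coefficients. The first is a standard consequence of the Rankin--Selberg method, which we prove for the sake of uniformity in the weight.

\begin{lemma}\label{lem:coeff}
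Fix $g$ and $\delta>0$. Uniformly for $\alpha,\alpha'\in I$ and $X\ge\frac12$ we have
\begin{align}
 \sum_{n\le X}|a_\alpha(n)|^2&=C_\alpha X+O(X^{2/3+\delta}),\label{eq:RS}\\
 \sum_{X<n\le2X}|a_\alpha(n)-a_{\alpha'}(n)|^2&\ll|\alpha-\alpha'|\,X\log^2(4X).\label{eq:Holder}
\end{align}
\end{lemma}

\begin{proof}
Let $E_\fa(z,s)$ be the Eisenstein series of $\Gamma_0(q)$ at the cusp $\fa$. Unfolding gives
\[
 \int_{\Gamma_0(q)\backslash\mathbb H}F(z)E_\fa(z,s)\,\frac{dx\,dy}{y^2}=(4\pi)^{1-k-s}\Gamma(s+k-1)D_\fa(s),
\]
where $D_\infty(s)=\sum|a_\alpha(n)|^2(n+\alpha)^{-s}$ and $D_\fa$ is formed in the same way from the expansion of $f$ at $\fa$. By Hecke's bound at $\fa$, we have $D_\fa(s)\ll1$ for $\re s=1+\delta$. The residue of $D_\infty$ at $s=1$ is $C_\alpha$.

Let $E(z,s)$ be the Eisenstein series of level one, and put $\zeta_q(s)=\sum_{(m,q)=1}m^{-s}$. Then
\[
 \zeta_q(2s)E_\infty(z,s)=\zeta(2s)\sum_{d\mid q}\mu(d)(qd)^{-s}E(qz/d,s),\qquad
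 E(qz/d,s)=\sum_\fa m_{\fa,d}^s\,E_\fa(z,s)
\]
with constants $m_{\fa,d}>0$. The function $\pi^{-s}\Gamma(s)\zeta(2s)E(z,s)$ is invariant under $s\mapsto1-s$, and its only poles are simple ones at $0$ and $1$. It follows that $D^*(s)=\zeta_q(2s)D_\infty(s)$ has finite order, that its only pole is at $s=1$, and that
\[
 D^*(s)\ll\Big|\frac{\Gamma(1-s)\Gamma(k-s)}{\Gamma(s)\Gamma(s+k-1)}\Big|\ll(1+|s|)^{2+4\delta}\qquad(\re s=-\delta).
\]
The coefficients of $D^*$ are nonnegative. We bound the indicator function of $[0,X]$ above and below by smooth functions which pass from $1$ to $0$ on an interval of length $hX$, apply Mellin inversion, and shift to $\re s=-\delta$. This gives
\[
 \sum_{\substack{m^2(n+\alpha)\le X\\(m,q)=1}}|a_\alpha(n)|^2=\zeta_q(2)C_\alpha X+O(hX+h^{-2-4\delta}).
\]
With $h=X^{-1/3}$ the error is $O(X^{2/3+2\delta})$, and this bound is trivial for $0<X\le8$. M\"obius inversion in $m$ proves \eqref{eq:RS}, after renaming $\delta$.

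For \eqref{eq:Holder}, put $y=1/X$ and $P_\alpha(x)=y^{k/2}e(-\alpha x)f_\alpha(x+iy)$. Then $P_\alpha\ll1$, and for $0\le x\le1$,
\[
 \frac{\partial P_\alpha(x)}{\partial\alpha}\ll\log(4X)+|\log\eta(z)|+|\log\eta(qz)|,\qquad z=x+iy.
\]
We have
\[
 \log\eta(z)=\frac{\pi iz}{12}-\sum_{m\ge1}\frac1m\,\frac{e(mz)}{1-e(mz)}.
\]
The last fraction has $L^1$ norm $O(\log(4X))$ in $x$ if $m\le X$, and $O(e^{-m/X})$ otherwise. Hence
\[
 \int_0^1|P_\alpha-P_{\alpha'}|^2\,dx\ll\int_0^1|P_\alpha-P_{\alpha'}|\,dx\ll|\alpha-\alpha'|\log^2(4X).
\]
The $n$th Fourier coefficient of $P_\alpha$ is $X^{-1/2}a_\alpha(n)$ times $((n+\alpha)y)^{(k-1)/2}e^{-2\pi(n+\alpha)y}$. For $X<n\le2X$ this last factor is $\asymp1$ and has bounded derivative in $\alpha$. Parseval's identity and Hecke's bound complete the proof.
\end{proof}

Let $\theta(t)=\theta_\alpha(t)$ be a continuous argument of $\gamma(\frac12+it)$ with $\theta(0)=0$. By Stirling's formula, for $t\asymp T$ we have
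\begin{equation}\label{eq:theta}
 \theta'(t)=\cL+O(1),\qquad\theta^{(j)}(t)\ll_j T^{1-j}\quad(j\ge2),\qquad\partial\theta/\partial\alpha\ll1.
\end{equation}
Put $u_n=1-(\log n)/\cL$ and $z_n=e^{i\theta(t)}a_\alpha(n)n^{-1/2}(n+\alpha)^{-it}$. We define
\[
 G_T(w)=\frac1{\sqrt{2\cL}}\sum_{1\le n\le T^{3/5}}\big(z_ne^{iu_nw}+\bar z_ne^{-iu_nw}\big),
\]
and we let $B_T(w)$ be the same sum over $T^{3/5}<n\le T$.

\begin{lemma}\label{lem:afe}
Fix $f$. Locally uniformly in $w\in\C$ we have
\[
 \|G_T(w)\|+\|B_T(w)\|\ll1,\qquad\|Z_T(w)-G_T(w)-B_T(w)\|\ll\cL^{-1/2}.
\]
The bounds \eqref{eq:B} hold for $C_\alpha^{-1/2}B_T$ up to $o(1)$ as $T\to\infty$.
\end{lemma}

\begin{proof}
The first bound follows from \eqref{eq:MV} and \eqref{eq:RS}. Put $s=\frac12+it+iw/\cL$. As in \cite[Theorem 5.3]{IK}, the functional equation gives
\[
 \Lambda(s,f)=\Lambda_0(s)+\overline{\Lambda_0(1-\bar s)},\qquad
 \Lambda_0(s)=\frac1{2\pi i}\int_{(3/4)}\Lambda(s+z,f)e^{z^2}\frac{dz}z.
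\]
The range $|z|>\cL$ is negligible. Elsewhere $\gamma(s+z)/\gamma(s)=(i\sqrt q\,t/2\pi)^z(1+O(\cL^2/T))$. Thus
\[
 \frac{\Lambda_0(s)}{\gamma(s)}=\sum_{n\ge0}\frac{a_\alpha(n)}{(n+\alpha)^s}V\Big(\frac{n+\alpha}t\Big)+O(T^{-1/5}),\qquad
 V(x)=\frac1{2\pi i}\int_{(3/4)}\Big(\frac{i\sqrt q}{2\pi x}\Big)^ze^{z^2}\frac{dz}z.
\]
Let $V_n(t)=V((n+\alpha)/t)-\mathbf 1_{n\le T}$. Contour shifts show that $V_n(t)$ and $tV_n'(t)$ are $O(\min((n+1)/T,T/(n+1))^{10})$. We write $V_n(t)=V_n(T)+\int_T^tV_n'$ and apply Minkowski's inequality and \eqref{eq:MV}. This shows that replacing $V$ by the cutoff $n\le T$ costs $O(1)$ in norm. Omitting $n=0$ and replacing $(n+\alpha)^{-1/2-iw/\cL}$ by $n^{-1/2-iw/\cL}$ also costs $O(1)$. Since
\[
 \gamma(s)=|\gamma(\tfrac12+it)|\,e^{i\theta(t)+iw}(1+O(1/\cL)),
\]
the second bound follows.

For the last claim, fix $\ep>0$. The terms with $n>T^{1-\ep}$ have norm $O(\sqrt\ep)$. For the others, replace the indicator function of $[T,2T]$ by a smooth majorant $\omega(t/T)$ with $\int\omega\le1+\ep$, and expand the square. The terms $z_m\bar z_n$ with $m\ne n$ have frequency $\gg T^{-1+\ep}$. By \eqref{eq:theta}, the phase of $z_mz_n$ has derivative at least $\ep\cL$. Both kinds of terms are negligible by repeated integration by parts. The diagonal terms give the integrals in \eqref{eq:B}, by \eqref{eq:RS} and partial summation. Now let $\ep\to0$.
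\end{proof}

It remains to find the joint distribution of $G_T$ and $B_T$. In the next two sections we prove the following statement, in which the coefficients do not depend on $\alpha$.

\begin{proposition}\label{prop:clt}
Fix $0<\ep<\frac1{10}$ and $A\ge1$. Let $\theta:[T,2T]\to\R$ be measurable. Let $(\beta_n)_{1\le n\le T}$ be complex numbers such that, for every $\delta>0$,
\begin{equation}\label{eq:beta}
 \sum_{x<n\le x+y}|\beta_n|^2\ll_\delta\frac{y+x^{2/3+\delta}}{x\cL}\qquad(x\ge1,\ 0<y\le x).
\end{equation}
For a set $\cN\subset[1,T]$ put
\[
 X_\cN=X_\cN(t,\alpha)=2\re\Big(e^{i\theta(t)}\sum_{n\in\cN}\beta_n(n+\alpha)^{-it}\Big).
\]
Let $\cS=(T^\ep,T^{3/5-\ep}]$, $\cT=(T^{3/5},T]$ and $v=2\sum_{n\in\cS}|\beta_n|^2$. Then
\[
 \E\,e^{i(X_\cS+X_\cT)}=e^{-v/2}\,\E\,e^{iX_\cT}+O\big((\log\cL)^{-1/2}\big)
\]
for all $\alpha\in I$ outside a set of measure $O(\cL^{-A})$. The implied constants depend only on $I$, $\ep$, $A$ and the constants in \eqref{eq:beta}.
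\end{proposition}

\begin{proof}[Proposition \ref{prop:clt} implies Theorem \ref{thm:limit}]
Fix $g$ and finitely many rational numbers $x_j,\xi_j,\xi_j'$. We claim that for almost every $\alpha$, as $T\to\infty$ through $(T_m)$,
\begin{equation}\label{eq:factor}
 \E\,e^{i\sum\xi_jG_T(x_j)+i\sum\xi_j'B_T(x_j)}-e^{-C_\alpha\sigma^2/2}\,\E\,e^{i\sum\xi_j'B_T(x_j)}\longrightarrow0.
\end{equation}
Here $\sigma^2=\int_{2/5}^1|\sum\xi_je^{iux_j}|^2du$ is the variance of $\sum\xi_jG(x_j)$.

Divide $I$ into $O(\cL^3)$ intervals of length at most $\cL^{-3}$, and let $\alpha_0$ be an endpoint of the one containing $\alpha$. In $z_n$, replace $a_\alpha(n)$ and $\theta_\alpha$ by $a_{\alpha_0}(n)$ and $\theta_{\alpha_0}$, but keep $(n+\alpha)^{-it}$. By \eqref{eq:MV}, \eqref{eq:Holder} and \eqref{eq:theta}, this changes $G_T(x_j)$ and $B_T(x_j)$ by $O(\cL^{-1/2})$ in norm. Restricting $G_T$ to $n\in\cS$ costs $O(\sqrt\ep)$. We apply the proposition with $A=7$ and
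\[
 \beta_n=\frac{a_{\alpha_0}(n)}{\sqrt{2n\cL}}\sum_j\xi_je^{iu_nx_j},
\]
using $\xi_j'$ in place of $\xi_j$ for $n\in\cT$. By \eqref{eq:RS}, condition \eqref{eq:beta} holds uniformly in $\alpha_0$, and $v=C_\alpha\sigma^2+O(\ep)+o(1)$. The exceptional sets for all $\alpha_0$ have total measure $O(\cL^{-4})$, which is $O(m^{-2})$ when $T=T_m$. By the Borel--Cantelli lemma, for almost every $\alpha\in I$ the left side of \eqref{eq:factor} is $O(\sqrt\ep)+o(1)$. Letting $\ep\to0$ along a sequence and exhausting $(0,\infty)$ by intervals $I$ proves the claim.

For each level, weight and nebentypus, the symmetric forms together with $0$ make up a finite-dimensional real vector space. Choose a countable dense subset of each of these countably many spaces. Outside one null set of $r$, \eqref{eq:factor} holds for all the chosen $g$ and all rational data. It then holds for all symmetric $g$. Indeed, $G_T(x)$ and $B_T(x)$ are $\R$-linear in $g$, their mean squares are $O(C_\alpha)+o(1)$ with implied constant independent of $g$, and $C_\alpha$ is a quadratic form in $g$.

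By Lemma \ref{lem:afe}, Cauchy's formula and Montel's theorem, the laws of $C_\alpha^{-1/2}(G_T,B_T)$ are tight on $\cH^2$. The values at rational points generate the Borel $\sigma$-algebra of $\cH$. So \eqref{eq:factor} shows that every limit has the form $(G,B)$, with $G$ as in \eqref{eq:G} and $B$ independent of $G$. Lemma \ref{lem:afe} and Fatou's lemma give \eqref{eq:B} and the convergence of $C_\alpha^{-1/2}Z_T$ to $G+B$. Finally, replacing $w$ by $w+x$ in $Z_T$ amounts to replacing $t$ by $t+x/\cL$ and multiplying by $1+O(1/\cL)$. This proves translation invariance.
\end{proof}

\section{Preliminaries for the proof of Proposition \ref{prop:clt}}

We split $\cS$ into well separated blocks. Put
\[
 R=\cL^{2A+4},\qquad\lambda=(\log\cL)^2,\qquad\nu=\lambda/\cL.
\]
Both $R$ and $e^\lambda$ are $T^{o(1)}$. By \eqref{eq:beta},
\begin{equation}\label{eq:mass}
 \sum_{x<n\le xe^h}|\beta_n|^2\ll h/\cL\qquad(x\ge T^{\ep/2},\ h\ge1/R).
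\end{equation}
Let $M_1=T^{3/5-\ep}$, $M_{j+1}=M_je^{-\lambda}R^{-5}$ and $\cN_j=(M_je^{-\lambda},M_j]$. Let $J\le1/\nu$ be the last index with $\cN_J\subset\cS$. For $1\le j\le J$ put
\[
 X_j=X_{\cN_j},\qquad v_j=2\sum_{n\in\cN_j}|\beta_n|^2,\qquad S_j=X_\cT+X_1+\dots+X_j,
\]
and put $S_0=X_\cT$. Then $v_j\ll\nu$, and $\|X_j\|^2\ll\nu$ for every $\alpha$. The integers of $\cS$ which lie in no block contribute $O((J\log R+\lambda)/\cL)=O(1/\log\cL)$ to $\sum|\beta_n|^2$. By \eqref{eq:MV} it therefore suffices to bound
\[
 \mathcal D(\alpha)=\E\,e^{iS_J}-e^{-(v_1+\dots+v_J)/2}\,\E\,e^{iS_0}.
\]

By repeated bisection we obtain nested partitions $\cP_1,\dots,\cP_{J+1}$ of $I$, where the intervals of $\cP_j$ have common length $\asymp R^3M_j/T$. Let $\langle h\rangle_j$ denote the function of $\alpha$ which on each interval of $\cP_j$ equals the mean of $h$ over that interval. On such an interval $X_j$ oscillates rapidly, while the earlier sums hardly change. Indeed, differentiation in $\alpha$ multiplies the $n$th term by $-it/(n+\alpha)$. So if $\alpha,\alpha'$ lie in the same interval of $\cP_j$, then \eqref{eq:MV} gives
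\begin{equation}\label{eq:slow}
 \|X_\cN(\cdot,\alpha)-X_\cN(\cdot,\alpha')\|\ll R^{-2}\qquad\text{for every }\cN\subset(R^5M_j,T].
\end{equation}
This applies to $S_{j-1}$ and to $X_{j-1}$.

Let $F_j(t,\alpha)=e^{iS_{j-1}(t,\alpha_j)}$, where $\alpha_j$ is the left endpoint of the interval of $\cP_j$ containing $\alpha$. Define
\[
 \Theta_j(x)=e^{ix}-1-ix+\tfrac12v_j,\qquad U_j(\alpha)=\E[F_jX_j],\qquad Q_j(\alpha)=\E[F_j\Theta_j(X_j)].
\]
For real $x$ we have
\begin{equation}\label{eq:Theta}
 |\Theta_j(x)|\le\tfrac12(x^2+v_j),\qquad|\Theta_j'(x)|\le2,\qquad\Theta_j(x)=-\tfrac12(x^2-v_j)+O(|x|^3).
\end{equation}

\begin{lemma}\label{lem:telescope}
Let $c_j=e^{-(v_{j+1}+\dots+v_J)/2}$. For every $\alpha\in I$ we have
\[
 \mathcal D=\sum_{j\le J}c_j\big(iU_j+\langle Q_j\rangle_j\big)+\sum_{j\le J}c_j\big(\langle Q_j\rangle_{j+1}-\langle Q_j\rangle_j\big)+O(\nu).
\]
The second sum is $O(\nu^{1/4})$ outside a set of measure $O(\cL^{-A})$.
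\end{lemma}

\begin{proof}
By telescoping,
\[
 \mathcal D=\sum_{j\le J}c_j\,\E\big[e^{iS_{j-1}}(e^{iX_j}-e^{-v_j/2})\big].
\]
We have $e^{iX_j}-e^{-v_j/2}=iX_j+\Theta_j(X_j)+O(\nu^2)$. By \eqref{eq:slow}, replacing $e^{iS_{j-1}}$ by $F_j$ costs $O(R^{-2})$. Since $F_j$ is constant in $\alpha$ on the intervals of $\cP_{j+1}$, \eqref{eq:slow} and \eqref{eq:Theta} also give $Q_j=\langle Q_j\rangle_{j+1}+O(R^{-2})$. This proves the formula.

The terms of the second sum are martingale differences for the partitions $\cP_j$. They are $O(\nu)$ everywhere, by \eqref{eq:Theta}. By Azuma's inequality \cite{Azuma}, their sum exceeds $\nu^{1/4}$ in absolute value on a set of measure
\[
 \ll\exp\big(-c\nu^{1/2}/(J\nu^2)\big)\le\exp(-c\nu^{-1/2})
\]
for some $c>0$.
\end{proof}

\section{Proof of Proposition \ref{prop:clt}}

We must bound $U_j$ and $\langle Q_j\rangle_j$. Fix $j$ and write $M=M_j$, so that $T^\ep\le M\le T^{3/5-\ep}$. In this section $m,n,n_1,\dots,n_4$ run over $\cN_j$. Fix a smooth function $\omega\ge\mathbf 1_{[1,2]}$ supported in $[\frac12,3]$, and let $\E_\omega$ denote integration against $\omega(t/T)\,dt/T$. We call a quantity negligible if it is $O(T^{-100})$.

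\subsection{A weighted count}
For a quadruple $(n_1,n_2,n_3,n_4)$ put
\[
 p=n_1n_2-n_3n_4,\qquad s=n_1+n_2-n_3-n_4.
\]
Call it \emph{diagonal} if $\{n_1,n_2\}=\{n_3,n_4\}$, which is equivalent to $p=s=0$. Let $H=M^2T^{-1+\ep/2}$. The exponent $\frac35$ enters through the inequality
\begin{equation}\label{eq:H}
 H\le M^{1/3}T^{-7\ep/6}.
\end{equation}

\begin{lemma}\label{lem:count}
The sum of $|\beta_{n_1}\beta_{n_2}\beta_{n_3}\beta_{n_4}|$ over the non-diagonal quadruples with $|p|,|s|\le H$ is $O(T^{-\ep})$.
\end{lemma}

\begin{proof}
We may assume that $H\ge1$, since otherwise the sum is empty. We have
\[
 (n_3-n_1)(n_4-n_1)=sn_1-p.
\]
After interchanging $n_3$ and $n_4$ if necessary, $d=n_3-n_1$ therefore satisfies $|d|\le\sqrt{2HM}$. Put $d'=n_2-n_4$. Then
\[
 d'-d=s,\qquad d'n_1-dn_4=p.
\]
In particular $|d|,|d'|\le3\sqrt{HM}\le M^{2/3}$. If $d=0$, then $|d'|n_1\le H<n_1$, so $d'=0$ and the quadruple is diagonal. Hence $d\ne0$, and similarly $d'\ne0$. The second equation also gives $|d'|\le2e^\lambda|d|$.

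Given $(n_1,n_3)$, there are thus $O(\min(H,e^\lambda|d|))$ choices for $d'$, and then at most $1+2H/|d|$ choices for $n_4$. This makes $O(e^\lambda H)$ choices for $(n_2,n_4)$. The same holds with the two pairs interchanged. Using $2|\beta_{n_1}\beta_{n_2}\beta_{n_3}\beta_{n_4}|\le|\beta_{n_1}\beta_{n_3}|^2+|\beta_{n_2}\beta_{n_4}|^2$ and \eqref{eq:beta}, we find that the sum is
\[
 \ll e^\lambda H\sum_{|m-n|\le M^{2/3}}|\beta_m\beta_n|^2\ll e^{O(\lambda)}HM^{-1/3+\delta}.
\]
The lemma follows from \eqref{eq:H} with $\delta=\ep/10$.
\end{proof}

\subsection{A mean value theorem in $t$ and $\alpha$}

\begin{lemma}\label{lem:mean}
Let $|c(m,n)|\le|\beta_m\beta_n|$. Then
\[
 \int_I\E_\omega\Big|\sum_{m,n}c(m,n)(m+\alpha)^{-it}(n+\alpha)^{\pm it}\Big|^2d\alpha\ll\sum_{m,n}|c(m,n)|^2+T^{-\ep},
\]
provided that $c(n,n)=0$ for all $n$ when the sign is $+$.
\end{lemma}

\begin{proof}
Let $\psi\ge\mathbf 1_I$ be smooth and supported in a compact interval $I'\subset(0,\infty)$. We insert $\psi(\alpha)$ and expand the square. This produces the integrals
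\[
 \int\psi(\alpha)\,\E_\omega e^{-it\Phi(\alpha)}\,d\alpha,\qquad
 \Phi(\alpha)=\log\frac{(n_1+\alpha)(n_2+\alpha)}{(n_3+\alpha)(n_4+\alpha)}=\log\Big(1+\frac{p+s\alpha}{P}\Big),
\]
where $P=(n_3+\alpha)(n_4+\alpha)=M^2T^{o(1)}$. The diagonal quadruples contribute $O(\sum|c(m,n)|^2)$; this uses $c(n,n)=0$ when the sign is $+$. By Lemma \ref{lem:count}, it remains to show that the integral is negligible when $\max(|p|,|s|)>H$.

Let $K=2+2\max I'$. If $|p|>K|s|$, then $|p+s\alpha|\ge|p|/2\ge H/2$. Hence $|\Phi|\ge T^{-1+\ep/3}$, and the integral over $t$ is negligible. Otherwise $|s|\ge H/K$ and $(p+s\alpha)/P\ll|s|/P=o(1)$. Therefore
\[
 \Phi'=(1+o(1))\,s/P,\qquad\Phi^{(i)}\ll_i|s|/P\quad(i\ge2)
\]
on $I'$. Since $t|s|/P\ge T^{\ep/3}$, the integral over $\alpha$ is negligible by repeated integration by parts.
\end{proof}

\subsection{Local moments}
A shift of $\alpha$ by $y/t$ multiplies the $n$th term by nearly $e^{-iy/n}$. Put $Y=R^2M$ and
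\[
 u(y)=u(t,\alpha,y)=\sum_n\beta_n(n+\alpha)^{-it}e^{-iy/n},\qquad\widetilde X(y)=2\re\big(e^{i\theta(t)}u(y)\big).
\]
For $0\le y\le Y$ and $T\le t\le2T$ we have
\[
 t\log\frac{n+\alpha+y/t}{n+\alpha}=\frac yn+O\Big(\frac Y{n^2}+\frac{Y^2}{Tn^2}\Big)=\frac yn+O(T^{o(1)}/M).
\]
Since $\sum|\beta_n|\ll M^{1/2}$, it follows that
\begin{equation}\label{eq:shift}
 X_j(t,\alpha+y/t)=\widetilde X(y)+O(T^{-\ep/3}).
\end{equation}

\begin{lemma}\label{lem:local}
There is a function $b_j\ge0$ on $I$ with $\int_Ib_j\ll R^{-1/2}$ such that, for every $\alpha\in I$,
\[
 \E\Big|\frac1Y\int_0^Y\Theta_j(\widetilde X(y))\,dy\Big|\ll\nu^{3/2}+b_j(\alpha).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:Theta} there are a quadratic term and a cubic term to estimate. For the first, write
\[
 \widetilde X^2-v_j=2\big(|u|^2-\tfrac12v_j\big)+2\re\big(e^{2i\theta}u^2\big).
\]
The means of $|u|^2-\frac12v_j$ and of $u^2$ over $0\le y\le Y$ are sums of the two kinds in Lemma \ref{lem:mean}, with
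\[
 |c(m,n)|\le|\beta_m\beta_n|\min\Big(1,\frac2{Y|1/m\mp1/n|}\Big).
\]
We have $|1/m\mp1/n|\ge|\log(m/n)|/M$, so the minimum is at most $2/R$ when $|\log(m/n)|>1/R$. The other pairs contribute $O(1/R)$ to $\sum|c(m,n)|^2$, by \eqref{eq:mass}. Lemma \ref{lem:mean} and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:quadratic}
 \int_I\E\Big|\frac1Y\int_0^Y(\widetilde X(y)^2-v_j)\,dy\Big|\,d\alpha\ll R^{-1/2}.
\end{equation}

For the cubic term we bound the fourth moment by the method of \cite{Fefferman,Cordoba}. Write $u=\sum_iu_i$, where $u_i$ contains the terms with $i<R\log n\le i+1$. Consider the measure
\[
 d\mathfrak m=\omega\Big(\frac tT\Big)\Big(\frac{\sin(y/2Y)}{y/2Y}\Big)^2\frac{dt\,dy}{TY}.
\]
It has bounded mass, and it is $\gg dt\,dy/(TY)$ on $[T,2T]\times[0,Y]$. For fixed $\alpha$, the contribution of a quadruple to $\int u_{i_1}u_{i_2}\overline{u_{i_3}u_{i_4}}\,d\mathfrak m$ is negligible unless $|\Phi(\alpha)|\le T^{-1/2}$ and
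\[
 \Big|\frac1{n_1}+\frac1{n_2}-\frac1{n_3}-\frac1{n_4}\Big|\le\frac1Y.
\]
The first condition implies $\log(n_1n_2/n_3n_4)\ll T^{-\ep}$. Put $\delta_1=\frac12|\log(n_1/n_2)|$ and $\delta_2=\frac12|\log(n_3/n_4)|$. Since $1/n_1+1/n_2=2(n_1n_2)^{-1/2}\cosh\delta_1$, the second condition then gives
\[
 \tfrac12(\delta_1-\delta_2)^2\le|\cosh\delta_1-\cosh\delta_2|\ll M/Y+e^\lambda T^{-\ep}\ll R^{-2}.
\]
So, up to order, $(i_3,i_4)=(i_1,i_2)+O(1)$. With $\Sigma=\sum_i|u_i|^2$ we conclude that
\[
 \int|u|^4d\mathfrak m\ll\sum_{i_1,i_2}\int|u_{i_1}u_{i_2}|^2d\mathfrak m+T^{-1}=\int\Sigma^2d\mathfrak m+T^{-1}\ll\nu^2+b(\alpha),
\]
where $b(\alpha)=\int(\Sigma-\frac12v_j)^2d\mathfrak m$. For each $y$, the function $\Sigma-\frac12v_j$ is a sum as in Lemma \ref{lem:mean}, supported on $0<|\log(m/n)|\le1/R$. Hence $\int_Ib\ll1/R$, by \eqref{eq:mass}. H\"older's inequality now gives
\[
 \E\,\frac1Y\int_0^Y|\widetilde X(y)|^3dy\ll\nu^{3/2}+b(\alpha)^{3/4},\qquad\int_Ib^{3/4}\ll R^{-3/4}.
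\]
Together with \eqref{eq:quadratic} this proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{prop:clt}}
Let $W$ be an interval of $\cP_j$. On $W$ the function $F_j$ depends only on $t$.

We begin with $U_j$. For $\alpha,\alpha'\in W$ put $\mathcal K(\alpha,\alpha')=\E_\omega[u(t,\alpha,0)\overline{u(t,\alpha',0)}]$. The terms with $m\ne n$ are negligible, because $|m+\alpha-n-\alpha'|\ge\frac12$ and $M\le T^{3/5}$. Thus
\[
 \mathcal K(\alpha,\alpha')\ll(1+T|\alpha-\alpha'|/M)^{-2}.
\]
By Schur's test, the map $h\mapsto\int_Wh(\alpha)u(\cdot,\alpha,0)\,d\alpha$ from $L^2(W)$ to $L^2([T,2T],dt/T)$ has norm $O((M/T)^{1/2})$. By duality,
\[
 \int_W\big|\E[\varphi(t)u(t,\alpha,0)]\big|^2d\alpha\ll M/T\qquad\text{whenever }|\varphi|\le1.
\]
Taking $\varphi=F_je^{i\theta}$ and $\varphi=\overline{F_j}e^{i\theta}$, and recalling that $|W|\asymp R^3M/T$, we obtain
\begin{equation}\label{eq:U}
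 \int_I|U_j|^2d\alpha\ll R^{-3}.
\end{equation}

We turn to $Q_j$. Let $W^*$ be the union of the two intervals of length $Y/T$ which begin at the endpoints of $W$. For $0\le y\le Y$,
\[
 \Big|\int_W\big(\Theta_j(X_j(t,\alpha))-\Theta_j(X_j(t,\alpha+y/t))\big)\,d\alpha\Big|\le\int_{W^*}|\Theta_j(X_j(t,\alpha))|\,d\alpha.
\]
By \eqref{eq:MV} and \eqref{eq:Theta}, the right side has expectation $O(Y/T)=O(|W|/R)$. We multiply the difference by $F_j$, average over $y$ and $t$, and use \eqref{eq:shift} and Lemma \ref{lem:local}. This gives
\begin{equation}\label{eq:Q}
 |\langle Q_j\rangle_j|\ll\nu^{3/2}+\langle b_j\rangle_j+1/R.
\end{equation}

By \eqref{eq:U} and Lemma \ref{lem:local}, the integral over $I$ of $\sum_j(|U_j|+\langle b_j\rangle_j)$ is $O(JR^{-1/2})=O(\cL^{-A-1})$. This sum is therefore at most $1/\cL$ outside a set of measure $O(\cL^{-A})$. Since $J\nu^{3/2}\le\nu^{1/2}$, Lemma \ref{lem:telescope} and \eqref{eq:Q} show that $\mathcal D(\alpha)\ll\nu^{1/4}$ outside a set of measure $O(\cL^{-A})$. This proves the proposition. \qed

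\section{Proof of Theorems \ref{thm:main} and \ref{thm:horizontal}}\label{sec:final}

Let $\mathcal E$ be the null set of Theorem \ref{thm:limit}. Fix $f$ with $r\notin\mathcal E$, and a subsequence of $(T_m)$ along which $C_\alpha^{-1/2}Z_T$ converges to $Z=G+B$. For a Borel set $\cY\subset\R$ put
\[
 \kappa(\cY)=\pi\,\E\,\#\{w:\ Z(w)=0,\ 0<\re w<1,\ \im w\in\cY\},
\]
counting with multiplicity. We first estimate $\kappa$ and then return to $\Lambda(s,f)$.

\begin{lemma}\label{lem:real}
Almost surely the real zeros of $Z$ are simple, and
\[
 \frac{\sqrt{13}}5e^{-1/3}\le\kappa(\{0\})\le\frac{\sqrt{13}}5\cdot\frac{121}{117}.
\]
\end{lemma}

\begin{proof}
For real $x$, the variables $G(x)$ and $G'(x)$ are independent centered Gaussians with variances
\[
 \sigma_0^2=\int_{2/5}^1du=\frac35,\qquad\sigma_1^2=\int_{2/5}^1u^2du=\frac{39}{125}.
\]
Conditionally on $B$, the restriction of $Z$ to $\R$ is a smooth Gaussian process with mean $B$. Its zeros are simple by Bulinskaya's lemma, and their expected number is given by the Kac--Rice formula; see \cite[Chapters 1 and 3]{AW}. Averaging over $B$, we get
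\[
 \kappa(\{0\})=\frac{\sigma_1}{\sigma_0}\int_0^1\E\Big[e^{-B(x)^2/2\sigma_0^2}\,\Psi\Big(\frac{B'(x)}{\sigma_1}\Big)\Big]dx,\qquad
 \Psi(m)=\frac12\int_\R|m+v|\,e^{-v^2/2}dv.
\]
Here $\Psi(0)=1$, $\Psi'(0)=0$ and $\Psi''(m)=e^{-m^2/2}$, so $1\le\Psi(m)\le1+m^2/2$. By \eqref{eq:B} we have $\E B(x)^2\le\frac25$ and $\E B'(x)^2\le\frac8{375}$. The expectation is thus at least $e^{-1/3}$, by Jensen's inequality, and at most $1+\frac4{117}$. Finally, $\sigma_1/\sigma_0=\sqrt{13}/5$.
\end{proof}

\begin{lemma}\label{lem:complex}
We have $\kappa(\R)=1$. For $y\ge1$, both $\kappa((-y,y))$ and $\kappa([-y,y])$ are $1-\frac1{2y}+O(e^{-y/16})$.
\end{lemma}

\begin{proof}
The variable $\re G(w)$ is Gaussian with variance $\int_{2/5}^1\cosh^2(u\im w)\,du$ and is independent of $B$. Hence $\re Z(w)$ has a bounded density, and $\E|\log|Z(w)||$ is locally bounded. By translation invariance, $h(y)=\E\log|Z(x+iy)|$ does not depend on $x$, and it is even. The zero measure of $Z$ is $\frac1{2\pi}$ times the Laplacian of $\log|Z|$. Taking expectations, we see that $h$ is convex and $\kappa=\frac12h''$. So the two quantities in the lemma are the one-sided derivatives of $h$ at $y$.

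Let $y\ge1$ and $\tau^2=\frac12\int_{2/5}^1e^{2uy}du$. Write $Z(iy)/\tau=\xi+\xi'$, where
\[
 \xi=\frac1{2\tau}\int_{2/5}^1e^{uy}\,(dW_1+i\,dW_2)
\]
is a standard complex Gaussian. By \eqref{eq:G} and \eqref{eq:B}, $\|\xi'\|\ll e^{2y/5}/\tau\ll e^{-y/2}$. The density of $\re(\xi+\xi')$ is bounded uniformly in $y$, so $\log|\xi+\xi'|$ has bounded second moment, as does $\log|\xi|$. Outside an event of probability $O(e^{-y/4})$ we have $|\xi|\ge e^{-y/8}$ and $|\xi'|\le\frac12e^{-y/4}$. Applying the Cauchy--Schwarz inequality on that event, we obtain
\[
 h(y)=\log\tau+\E\log|\xi|+O(e^{-y/8})=y-\tfrac12\log y+c_0+O(e^{-y/8})
\]
with an absolute constant $c_0$. By convexity, the one-sided derivatives at $y$ lie between the backward and forward difference quotients with step $e^{-y/16}$. This proves the formula for $y\ge2$. Letting $y\to\infty$ gives $\kappa(\R)=1$, and the range $1\le y\le2$ is then trivial.
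\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:horizontal}]
Let $\kappa_T(\cY)$ be the proportion, among the zeros $\rho$ with $T<\im\rho\le2T$, of those with $(\frac12-\re\rho)\cL\in\cY$. Let $\kappa_T^*$ be the proportion which are simple and on the critical line. A zero $\rho$ corresponds to the zero
\[
 w=(\im\rho-t)\cL+i(\tfrac12-\re\rho)\cL
\]
of $Z_T$, and $0<\re w<1$ holds for $t$ in an interval of length $1/\cL$. By \eqref{eq:RvM},
\[
 \kappa_T(\cY)=\pi\,\E\,\#\{w:\ Z_T(w)=0,\ 0<\re w<1,\ \im w\in\cY\}+o(1),
\]
and there is a similar formula for $\kappa_T^*$.

By Hurwitz's theorem, the number of zeros in an open set is lower semicontinuous on $\cH\setminus\{0\}$. So is the number of simple real zeros in $(0,1)$, because non-real zeros occur in conjugate pairs. Along our subsequence we therefore have
\[
 \liminf\kappa_T^*\ge\kappa(\{0\}),\qquad\liminf\kappa_T(\cY)\ge\kappa(\cY)\quad\text{for open }\cY.
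\]
Since $\kappa_T(\R)=\kappa(\R)=1$, taking complements gives $\limsup\kappa_T(\cY)\le\kappa(\cY)$ for closed $\cY$. We apply these inequalities to the sets $\{0\}$, $(-y,y)$ and $[-y,y]$. The bounds of Lemmas \ref{lem:real} and \ref{lem:complex} do not depend on the subsequence. Hence both theorems hold for the zeros with $T<\im\rho\le2T$ as $T\to\infty$ through the whole sequence $(T_m)$.

We have $T_{m+1}/T_m\to1$, so by \eqref{eq:RvM} the same is true as $T\to\infty$ without restriction. It remains to sum over the intervals $(T/2^j,T/2^{j-1}]$ with $1\le j\le K$, and to let first $T$ and then $K$ tend to infinity. In Theorem \ref{thm:horizontal} these steps change $y$ by a factor $1+o(1)$, which does not affect the estimate.
\end{proof}

\end{document}
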